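\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, enumitem, hyperref}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{lemma}{Lemma}[section]
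\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{mydef}[lemma]{Definition}

\title{\sffamily\bfseries Zero-cycles on diagonal hypersurfaces of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d \geq 5$ be any odd integer. Assuming finiteness of Tate--Shafarevich groups, we prove the Hasse principle for zero-cycles of each degree on diagonal hypersurfaces of degree $d$ in at least six variables over $\Q$. When $d$ is a power of a prime $p$, we also prove weak approximation for zero-cycles modulo all powers of $p$.
\end{abstract}

\section{Introduction}
The index $\ind(X)$ of a variety $X$ is the greatest common divisor of the degrees of its closed points. For a quadric over a number field, the theorems of Hasse--Minkowski and Springer show that the index is the least common multiple of the local indices. This fails for general smooth projective varieties. A conjecture of Colliot-Th\'el\`ene \cite{CT95}, which goes back to Colliot-Th\'el\`ene--Sansuc and Kato--Saito, asserts that the Brauer group explains every failure of the local-global principle for zero-cycles.

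A smooth hypersurface $X$ of dimension at least $3$ has no nonconstant Brauer classes \cite[Appendix A]{PV}. Writing $X_v$ for the base change of $X$ to the completion at $v$, the conjecture therefore makes two predictions:
\begin{enumerate}
\item $\ind(X)$ is the least common multiple of the integers $\ind(X_v)$;
\item a family of local zero-cycles of the same degree can be approximated by a global zero-cycle in finitely many of the groups $\CH_0(X_v)/m$.
\end{enumerate}
Already for curves, the conjecture is known only if one assumes finiteness of Tate--Shafarevich groups \cite{Saito, CT99}. We shall use the following case of that assumption.
\begin{itemize}
\item[$(\mathrm{F}_p)$] For every power $n$ of $p$ and every curve $y^n = f$ over a number field, with $f$ a separable binary form of degree divisible by $n$, the $p$-primary part of the Tate--Shafarevich group of the Jacobian is finite.
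\end{itemize}
Under this hypothesis we establish the first prediction for a class of hypersurfaces of arbitrary odd degree, in a number of variables that does not grow with the degree.

\begin{theorem}
\label{tIndex}
Let $d \geq 5$ be odd and let $K_0$ be a number field. For each prime $p \mid d$, assume that $[K_0(\mu_p) : K_0]$ is even and that $(\mathrm{F}_p)$ holds. Let $F_1$ and $F_2$ be nonsingular forms of degree $d$ over $K_0$ in disjoint sets of at least three variables each, and let $X$ be the projective hypersurface $F_1 = F_2$. Then
\[
\ind(X) = \operatorname{lcm}_v \ind(X_v).
\]
\end{theorem}

The condition on $K_0$ holds whenever $K_0$ has a real place. In prime power degree we also obtain the $p$-primary part of the second prediction.

\begin{theorem}
\label{tApprox}
In the situation of Theorem \ref{tIndex}, suppose that $d$ is a power of $p$. Let $\delta \in \Z$, and let $\mathfrak{z}_v$ be a zero-cycle of degree $\delta$ on $X_v$ for every place $v$. Then for every finite set of places $S$ and every $N \geq 1$ there is a zero-cycle of degree $\delta$ on $X$ whose class in $\CH_0(X_v)/p^N$ equals that of $\mathfrak{z}_v$ for all $v \in S$.
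\end{theorem}

Taking $F_1$ and $F_2$ diagonal gives the following consequence. Note that the hypersurface is of general type as soon as $d > s$.

\begin{corollary}
Let $d \geq 5$ be odd, let $s \geq 6$ and let $a_1, \dots, a_s \in \Q^\ast$. Assume $(\mathrm{F}_p)$ for all $p \mid d$. Then
\[
a_1 x_1^d + \dots + a_s x_s^d = 0
\]
has a zero-cycle of degree $1$ over $\Q$ if and only if it has one over $\Q_\ell$ for every prime $\ell$.
\end{corollary}

\subsection{Related results}
Most known cases of the conjecture in higher dimension concern rationally connected varieties, or fibrations with rationally connected fibres, see Wittenberg \cite{Wit} and Harpaz--Wittenberg \cite{HW}. The circle method produces rational points on diagonal hypersurfaces, but only if the number of variables grows with $d$.

Swinnerton-Dyer \cite{SD} proved the Hasse principle for diagonal cubic threefolds over $\Q$, and for many diagonal cubic surfaces, assuming finiteness of Tate--Shafarevich groups. He covers the surface by a product of two curves, twists both curves until their Selmer groups are small, and concludes by a parity argument. We follow the same outline. It was adapted to Kummer varieties by Skorobogatov--Swinnerton-Dyer \cite{SSD} and Harpaz--Skorobogatov \cite{HS}, and Harpaz \cite{Har} added a second descent.

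The closest work to ours is that of Colliot-Th\'el\`ene--Scavia--Skorobogatov \cite{CSS}. Under a similar finiteness hypothesis, they prove a local-global result for zero-cycles of degree $1$ on general surfaces $y^2 = f_1(x_1) f_2(x_2)$, including surfaces of general type. They use quadratic twists, $2$-Selmer groups and the Cassels--Tate pairing. We also mention Yu's work \cite{Yu} on Selmer ranks of twists of superelliptic Jacobians, and the computation of the Brauer groups of the surfaces $f_1(x_0, x_1) = f_2(x_2, x_3)$ by Gvirtz-Chen--Skorobogatov \cite{GS}.

\subsection{Methods}
The descent arguments above twist by characters of order $2$ or $3$ and control one or two descents. Our theorems allow $d$ to be divisible by any odd prime power, and to prove them we control descents of unbounded depth.

Let $n = p^k$ be the $p$-part of $d$. Restricting $F_i$ to a line gives a binary form $f_i$, and we look for one $t$ such that both curves $y^n = t f_i$ have a divisor of degree $1$. Each Jacobian splits up to isogeny into $k$ factors. In Section \ref{sLocal} we arrange that every factor has odd rank. This produces points, but the points on the various factors must also glue along the isogeny. Section \ref{sSelmer} reformulates the problem in terms of Selmer classes modulo $p^N$ with prescribed localizations.

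In Section \ref{sDual} we relax the local conditions at auxiliary primes until the dual Selmer group vanishes. After that, classes with prescribed localizations exist for all of our twists at once, and even over group rings. This use of the dual Selmer group is familiar from Ramakrishna \cite{Ram}, and Koymans--Liu \cite[Lemma 3.2]{KL} apply it to quotients of group rings. What remains is to remove the ramification at the auxiliary primes.

On a cube of twists this ramification is a polynomial function, and the Chebotarev density theorem lets us prescribe its leading coefficients. The idea of controlling a high descent through iterated differences over cubes of twists is due to Smith \cite{Smith}. We give a direct argument in Sections \ref{sComb} and \ref{sVar}. One difficulty is that we may not adjoin $\mu_n$, as this extension can have degree divisible by $p$. The Galois action on $\Z_p[\mu_n]$ then interacts with the reciprocity law, which we handle by twisting with an induced module.

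We do not prove the conjecture in general, and our results are conditional on $(\mathrm{F}_p)$. The proof divides by $2$ throughout, which excludes even $d$. The condition on $K_0$ is needed for the parity argument. We need three variables on each side so that $f_i$ has Galois group $S_d$, so diagonal surfaces and threefolds are not covered.

\subsection{Notation}
Until Subsection \ref{ssFinal} the following conventions are in force.
\begin{itemize}
\item We fix an odd prime $p$, a power $n = p^k > 1$, an odd multiple $d \geq 5$ of $n$, and a number field $K$ with $[K(\mu_p) : K] = 2$. We write $G_v \subseteq G_K$ for a decomposition group at $v$, and $\partial a$ for the cocycle $g \mapsto ga - a$.
\item We put $L_j = K(\mu_{p^j})$, $L = L_k$ and $\Delta = \Gal(L/K) \subseteq (\Z/n)^\ast$. This group is cyclic, its order is twice a power of $p$, and it contains $-1$. Its augmentation ideal is $I_\Delta$.
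\item We fix a generator $\gamma$ of $\mu = \mu_n$. We put $\Lambda = \Z_p[\mu]/(\sum_{\zeta \in \mu} [\zeta])$, a local ring with maximal ideal $\fm$. The elements $x = \gamma - 1$ and $\lambda = \gamma - \gamma^{-1}$ are nonzerodivisors generating the same ideal, and $\Lambda/x = \Z/n$. We put $D = x^{-1} \Lambda$.
\item The group $\Delta$ acts on $\Lambda$ and $D$. A bar denotes the involution of a group ring that inverts group elements. On $\Lambda$ and $D$ it is the action of $-1 \in \Delta$.
\item For $1 \leq j \leq k$ we write $O_j \cong \Z_p[\zeta_{p^j}]$ for the quotient of $\Lambda$ by the $p^j$-th cyclotomic polynomial in $\gamma$.
\end{itemize}
We use Poitou--Tate duality and the Greenberg--Wiles formula as in \cite[8.6.7, 8.6.10, 8.7.9]{NSW} and \cite[Theorem 2.3.4]{MR04}.

\section{Local conditions}
\label{sLocal}
In this section we state the result on pairs of curves that underlies our main theorems. We then describe the relevant Galois modules and fix the parities of the Selmer ranks.

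\subsection{Pairs of curves}
Let $f$ be a binary form of degree $d$ and let $v$ be a finite place. We call $f$ \emph{smooth} at $v$ if, after a linear substitution over $K_v$, it is integral with unit discriminant. We call it \emph{nodal} at $v$ if, after such a substitution, it is integral, its discriminant has valuation $1$ and its reduction has exactly $d - 1$ distinct roots.

Fix separable binary forms $f_1, f_2$ of degree $d$ over $K$, and let $E$ be the splitting field of $f_1 f_2$. We assume:
\begin{itemize}
\item[(H1)] $\Gal(E(\mu_p)/K(\mu_p)) = S_d \times S_d$;
\item[(H2)] there are distinct finite places $v_{i, j} \nmid 2p$, for $i \in \{1, 2\}$ and $0 \leq j \leq k$, inert in $K(\mu_p)$, at which $f_i$ is nodal while $f_{3 - i}$ is smooth and has a local root.
\end{itemize}
As $S_d \times S_d$ has no quotient of order $p$, it is also the Galois group over $K(\mu_{p^\infty})$. Let $\Sigma_0$ be a finite set of places that avoids the $v_{i, j}$, contains the places above $2p\infty$, and contains every other place where $f_1$ or $f_2$ is not smooth. Let $C_{i, t}$ be the smooth projective curve $y^n = t f_i$, with $\mu$ acting on $y$.

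\begin{theorem}
\label{tCurves}
Assume $(\mathrm{F}_p)$ and let $N \geq 1$. For $v \in \Sigma_0$ let $t_v \in K_v^\ast$, and let $P_{i, v}$ be a divisor of degree $1$ on $C_{i, t_v}$ for $i = 1, 2$. Then there are $t \in K^\ast$, elements $r_v \in K_v^\ast$ with $t = t_v r_v^n$, and divisors $P_i$ of degree $1$ on $C_{i, t}$ with the following property. Under the isomorphism $y \mapsto r_v y$, the classes of $P_{i, v}$ and $P_i$ agree in $\Pic(C_{i, t} \otimes K_v)/p^N$ for all $v \in \Sigma_0$.
\end{theorem}

Everything below is done for both curves at once, and we usually drop the index $i$.

\subsection{The Tate module}
Let $J$ be the Jacobian of $C = C_{i, t}$. Put $J' = J/J^\mu$ and $T = T_p J' = x^{-1} T_p J$. Let $\widetilde{M}$ be the group of functions from the roots of $f$ to $\Z/n$ with sum zero, modulo the constant functions. It carries the standard perfect symmetric pairing $(\cdot, \cdot)$. Put $M = \widetilde{M}/p$. Part (ii) of the next lemma is well known, compare \cite{PS}.

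\begin{lemma}
\label{lTate}
\begin{enumerate}[label=(\roman*)]
\item The $\Lambda$-module $T$ is free of rank $d - 2$.
\item We have $T/xT = J^\mu \cong \widetilde{M}$ as Galois modules.
\item There is a perfect $G_K$-equivariant pairing $h: T \times T \to D(1)$, linear in the first variable, with $h(b, a) = -\overline{h(a, b)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\mathbb{C}$, the complement of the branch points retracts to a bouquet of $d - 1$ circles, all with the same monodromy, which generates $\mu$. The first homology group of the cover is therefore $\Z[\mu]^{d - 2} \oplus \Z$. Filling in the punctures kills exactly the $\mu$-invariants, and (i) follows.

Let $R_\alpha \in C$ be the point above the root $\alpha$. The map $a \mapsto \sum a_\alpha R_\alpha$, on integer vectors of sum zero, induces $\widetilde{M} \to J^\mu$. A function with $\mu$-invariant divisor is a power of $y$ times a function from $\PP^1$, so this map is injective. Both groups have order $n^{d - 2}$ by (i).

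Let $e$ be the Weil pairing and put $h(a, b) = \sum_\zeta e(a, \zeta b) [\zeta]$. This is a perfect pairing on $T_p J$ with values in the Tate twist of the augmentation ideal of $\Z_p[\mu]$. That ideal maps isomorphically onto $x \Lambda$, which gives (iii).
\end{proof}

Fix a ramification point $R$ and define the cocycle $c(g) = R - gR \in \widetilde{M}$.

\begin{lemma}
\label{lSd}
The $S_d$-module $M$ is absolutely irreducible. The groups $H^1(S_d, \widetilde{M})$ and $H^1(S_d, M)$ are generated by $c$, and $c$ is nonzero in the latter.
\end{lemma}

\begin{proof}
Given a nonconstant function $a$, some transposition $s$ makes $a - sa$ a nonzero multiple of $e_\alpha - e_{\alpha'}$. These differences span $M$, which proves irreducibility over any extension of $\FF_p$. Let $P$ be the permutation module over $\Z/n$ modulo constants. The first two integral homology groups of a symmetric group are $2$-groups, so Shapiro's lemma gives $H^0(S_d, P) = H^1(S_d, P) = 0$. Now use $0 \to \widetilde{M} \to P \to \Z/n \to 0$. The same argument works modulo $p$.
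\end{proof}

\begin{lemma}
\label{lNodal}
Suppose that $f$ is nodal at $v \nmid 2p$ and that $v(t) = 0$. Then $T$ is an orthogonal sum $T^+ \oplus T^-$ of free modules of ranks $d - 3$ and $1$. Inertia acts tamely, and a generator acts trivially on $T^+$ and as $-\zeta$ on $T^-$, where $\zeta$ generates $\mu$.
\end{lemma}

\begin{proof}
Over the maximal unramified extension we may write $tf = (u^2 - \pi) g(u)$ with $\pi$ a uniformizer. The normalization of the reduction $y^n = u^2 g(u)$ has genus $(n - 1)(d - 3)/2$. The substitution $u = \pi^{1/2} u_1$, $y = \pi^{1/n} y_1$ gives a second reduction $y_1^n = (u_1^2 - 1) g(0)$, of genus $(n - 1)/2$. These genera add up to the genus of $C$. Hence $J$ acquires good reduction over this tame extension, and the special fibre is the product of the two Jacobians. A generator of inertia acts trivially on the first curve and by $(u_1, y_1) \mapsto (-u_1, \zeta y_1)$ on the second. Finally, $u_1 \mapsto -u_1$ has rational quotient, so it acts as $-1$ on the Jacobian.
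\end{proof}

For arbitrary $t$ the action of inertia is multiplied by the $v(t)$-th power of a generator of $\mu$. The same holds if $f$ is smooth at $v$, in which case we put $T^+ = T$.

\begin{mydef}
A place $q \notin \Sigma_0$ is \emph{silent} if it splits in $K(\mu_p)$ and its Frobenius has cycle type $(1, d - 1)$ on the roots of both $f_1$ and $f_2$. We call $t \in K^\ast$ \emph{admissible} if $n \mid v(t)$ for every $v \notin \Sigma_0$ that is neither silent nor one of the $v_{i, j}$.
\end{mydef}

At a silent place, Frobenius has order prime to $p$ on $M$ and no eigenvalue $1$. So every finite module with composition factors among the $M_i$ and $M_i(1)$ has trivial local cohomology there, over $K$ and over each $L_j$. Moreover both curves have a local point there, whatever $t$ is.

\subsection{Parity of Selmer ranks}
Let $A_j$ be the quotient of $J'$ with Tate module $T_j = T \otimes_\Lambda O_j$, and put $W_j = A_j[p^\infty]$. The map $J' \to \prod_j A_j$ is an isogeny. The ring $O_j$ acts on the Selmer group $\Sel(L_j, W_j)$.

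\begin{prop}
\label{pParity}
There are an admissible $t_0$ and a silent place $q_0$ such that $t_0 \in t_v K_v^{\ast n}$ for $v \in \Sigma_0$, the valuation of $t_0$ is $0$ modulo $n$ at $v_{1, 0}$ and $v_{2, 0}$ and is $1$ modulo $n$ at $q_0$, and the following holds. Put
\[
\Sigma = \Sigma_0 \cup \{v_{i, j}\} \cup \{q_0\}.
\]
Let $t$ be admissible with $t/t_0 \in K_v^{\ast n}$ for all $v \in \Sigma$. Then for both curves and all $j$
\begin{equation}
\label{eStructure}
\Sel(L_j, W_j) \cong (O_j \otimes \Q_p/\Z_p)^r \oplus Z \oplus Z
\end{equation}
with $Z$ finite and $r$ odd.
\end{prop}

\begin{proof}
Let $t$ be any admissible element. Let $\iota$ be the involution in $\Gal(L_j/K)$, let $L_j^+$ be its fixed field, and let $\omega$ be the character of $L_j/L_j^+$.

The different of $O_j$ has odd valuation. Hence there is a scalar $\theta = \bar{\theta}$ such that $\Tr_{O_j/\Z_p}(\theta h)$ is a perfect alternating pairing on $T_j$, and this pairing is equivariant over $L_j^+$. By Flach \cite[Theorems 1 and 2]{Flach}, such a pairing induces a nondegenerate skew-symmetric pairing $\langle \cdot, \cdot \rangle$ on the Selmer group modulo its divisible part. It is $\iota$-invariant and satisfies $\langle \alpha a, b \rangle = \langle a, \bar{\alpha} b \rangle$. Following Mazur--Rubin \cite[Appendix A]{MR07}, consider $\langle a, \iota b \rangle$. This pairing is skew-symmetric and $O_j$ is self-adjoint for it. We obtain \eqref{eStructure} for some $r$.

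As $W_j$ has no $G_{L_j}$-invariants, $r$ has the parity of $\dim \Sel(L_j, W_j[\lambda])$. The two $\iota$-eigenspaces of this group are Selmer groups over $L_j^+$ for $W_j[\lambda]$ and for $W_j[\lambda] \otimes \omega \cong T_j/\lambda$, and they are dual to each other. The Greenberg--Wiles formula thus expresses $r$ modulo $2$ as a sum of local terms over the places $w$ of $L_j^+$. The term at $w$ depends only on the class of $t$ modulo local $n$-th powers. It vanishes at silent places and at places outside $\Sigma_0$ of good reduction. For finite $w \nmid p$, the sequence $0 \to W_j[\lambda] \to W_j \to W_j \otimes \omega \to 0$ shows that it equals
\begin{equation}
\label{eLocalTerm}
\log_p |H^0(G_w, W_j \otimes \omega)| - \log_p |H^0(G_w, W_j)|.
\end{equation}

Let $w$ lie above one of the places in (H2), and let $\phi$ be a Frobenius element at $w$. Then $w$ is inert in $L_j$, so $\phi$ is conjugate-linear on $T_j$. The part of $W_j$ coming from $T^-$ has no inertia invariants. Inertia acts on $T_j^+$ through the powers of a root of unity $\zeta \in O_j$. If $\zeta = 1$, then \eqref{eLocalTerm} is zero, because $\lambda$ conjugates $\phi$ to $-\phi$ on $T_j^+ \otimes \Q$.

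Suppose that $\zeta \neq 1$. Then $O_j/(\zeta - 1)$ has odd length and is killed by $p$. Modulo $2$, the term \eqref{eLocalTerm} is the length of the kernel of $\phi^2 - 1$ on $T_j^+/(\zeta - 1)$. The pairing $b(a, a') = h(a, \phi a')$ is perfect and bilinear. With $q \equiv -1 \bmod p$ the norm of $w$, we have
\[
b(a, a') - b(a', a) = b((1 + q^{-1} \phi^2) a, a').
\]
So our kernel is that of an alternating matrix, and its length has the parity of the rank of $T_j^+$. This rank is even for the nodal form and odd for the smooth form.

Each place of $K$ lies below an odd number of places of $L_j^+$. Therefore changing the valuation of $t$ at $v_{i, j}$ from $0$ to $p^{j - 1}$ changes the parity of $r$ precisely for the factors $A_{j'}$ of the curve $C_{3 - i, t}$ with $j' \geq j$. Going through $j = 1, \dots, k$, we can prescribe these valuations so that all $2k$ parities are odd.

It remains to find $t_0$ with the prescribed local classes. The maximal abelian extension of $K$ of exponent $n$ unramified outside $\Sigma_0 \cup \{v_{i, j}\}$ is linearly disjoint from $E(\mu_p)$. So there is a silent $q_0$ whose Frobenius in that extension is inverse to the Artin symbol of the prescribed classes. Class field theory now provides $t_0$.
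\end{proof}

\section{Expressing divisors as Selmer classes}
\label{sSelmer}
We now reduce Theorem \ref{tCurves} to two statements about cocycles. Fix $t_0$ and $\Sigma$ from Proposition \ref{pParity}, and identify $C_{i, t_v}$ with $C_{i, t_0}$ by choosing an $n$-th root of $t_0/t_v$. At $v \in \Sigma \setminus \Sigma_0$ each $f_i$ has a local factor of degree $1$ or $2$. As $n$ is odd, we may choose divisors $P_{i, v}$ of degree $1$ there too.

\begin{mydef}
Let $\Omega$ be a finite abelian $p$-group with an action of $\Delta$. A \emph{twisting datum} on a finite set of places $S \supseteq \Sigma$ is a cocycle $\kappa: G_K \to \Omega$, unramified outside the silent places, together with elements $e_v \in \Omega$ for $v \in S$ such that $\kappa|_{G_v} = \partial e_v$.
\end{mydef}

A Galois module with a compatible action of $\Omega$ can be twisted by letting $g$ act as $[\kappa(g)] g$. For $v \in S$, multiplication by $[e_v]$ is a $G_v$-isomorphism from the twisted module to the original one. We apply this isomorphism whenever we restrict a cocycle to $G_v$.

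If $\Omega \subseteq \mu$, the datum turns the curves $C_{i, t_0}$ into curves $C_{i, t}$ with $t$ as in Proposition \ref{pParity}, and $e_v$ corresponds to an $n$-th root of $t/t_0$ in $K_v$. We call $t$, with these roots, a \emph{twist}. Twisting does not change $T/xT$.

For $N \geq k$ let $\varphi_N: J' \to J$ be the isogeny induced by multiplication by $p^N$ on $J$. On $J'[p^N] = T/p^N$ it is the reduction map to $T/xT$. For $v \in \Sigma$, choose compatible points $Q_{v, N} \in J'(\overline{K_v})$ with $\varphi_N(Q_{v, N}) = P_v - R$. The cocycles $\partial Q_{v, N}$ define a cocycle $\ell_v: G_v \to T$. It represents the Kummer class of a point of $J'(K_v)$, and $\ell_v \equiv c \bmod x$.

\begin{mydef}
A \emph{solution of level $N$} for a twist $t$ consists, for each of the two curves, of a cocycle $z: G_K \to T/p^N$ such that
\begin{itemize}
\item $z$ is unramified outside $\Sigma$ and the silent places;
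\item $z \equiv c \bmod x$;
\item for $v \in \Sigma$ we have $z|_{G_v} = \ell_v + \partial m_v$ with $m_v \in xT/p^N T$.
\end{itemize}
The solution is \emph{realized at $j$} if, for both curves, the image of $z$ in $H^1(L_j, T_j/p^N)$ comes from $A_j(L_j)$.
\end{mydef}

A solution is in particular a Selmer class. The next two propositions are proved in Section~\ref{sMain}.

\begin{prop}
\label{pExist}
For every $N \geq k$, some twist has a solution of level $N$.
\end{prop}

\begin{prop}
\label{pRealize}
Assume $(\mathrm{F}_p)$. Let $1 \leq j \leq k$ and $N' \geq k$. Then there is $N$ with the following property. If some twist has a solution of level $N$ realized at all $j' < j$, then some twist has a solution of level $N'$ realized at all $j' \leq j$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{tCurves}, assuming the two propositions]
There are solutions of arbitrarily large level that are realized at every $j$. The $p$-part of the kernel of $H^1(K, J') \to \prod_j H^1(L_j, A_j)$ is killed by a power $p^e$ that depends only on $n$. Lowering the level by $e$ multiplies the image of $z$ in $H^1(K, J')$ by $p^e$. So there is a twist $t$ with a solution $z$ of level $N + k$ that is trivial in $H^1(K, J')$.

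Write $z = \partial Q$ with $Q \in J'(\overline{K})$, and put $P = \varphi_{N + k}(Q) + R$. This divisor class has degree $1$, and it is Galois invariant because $z \equiv c \bmod x$. For $v \in \Sigma$ the point $Q - Q_{v, N + k} - m_v$ lies in $J'(K_v)$. Hence
\[
P - P_v \in \varphi_{N + k}(J'(K_v)) \subseteq p^N J(K_v).
\]
Finally, $C$ has a divisor of degree $1$ over every completion. This is known at $\Sigma$ and at the silent places, and elsewhere it follows from good reduction and the Weil bound. The obstruction in $\mathrm{Br}(K)$ to representing $P$ by a rational divisor is thus locally trivial, hence trivial.
\end{proof}

\section{Auxiliary primes}
\label{sDual}
Fix a twist $t$ and an integer $N \geq k$. Our aim is to relax the local conditions so that every dual Selmer group we meet is zero.

\subsection{Choice of the primes}
The class $c$ becomes trivial over $E$, so primes that split completely in $K(T/p^N)$ do not suffice. We use the following lemma instead.

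\begin{lemma}
\label{lDetect}
Let $b \in H^1(L, M)$ be nonzero. Then there are $\sigma \in G_{K(\mu_{p^\infty})}$ and $y \in T$ such that $\sigma y = y$ and $(b(\sigma), y) \neq 0$ in $\FF_p$.
\end{lemma}

\begin{proof}
Put $G' = G_{K(\mu_{p^\infty})}$ and $G'' = G' \cap G_E$. We first find $\sigma_0 \in G'$ and $y$ with $\sigma_0 y \equiv y \bmod x$ and $(b(\sigma_0), y) \neq 0$. If $b$ is nonzero on $G''$, we take $\sigma_0 \in G''$. Otherwise $b$ vanishes on $G_{EL}$, as $M$ is irreducible and nontrivial. Then $b$ is a multiple of $c$ by Lemma \ref{lSd}. Label the roots by $\Z/d$, let $\sigma_0$ act as $\alpha \mapsto \alpha + 1$, and let $y$ lift the function $\alpha \mapsto \alpha \bmod n$. This function has sum zero and is fixed modulo constants, and $(c(\sigma_0), y) = -1$.

Let $\Gamma$ be the kernel of $b$ on $G''$. It suffices to find $g \in \Gamma$ with $g \sigma_0 y = y$. The group $G'$ preserves the Hermitian form $\lambda h$, whose reduction modulo $x$ is $S_d$-invariant and hence a unit multiple of $(\cdot, \cdot)$. Let $\Gamma_m$ be the group of $X \in \End(\widetilde{M})$ such that some element of $\Gamma$ acts as $1 + \lambda^m X$ modulo $\lambda^{m + 1}$.

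We claim that $\Gamma_1$ is the group $\mathrm{Sym}$ of all symmetric endomorphisms. The analogous map $G'' \to \End(\widetilde{M})$ lands in $\mathrm{Sym}$. By Lemma \ref{lNodal} at $v_{i, 0}$ and conjugation, its image contains $1 - s$ for every transposition $s$, and these elements span $\mathrm{Sym}$. Each of them is fixed by a copy of $S_2 \times S_{d - 2}$, which fixes no nonzero vector of $M$. So $M$ is not a quotient of $\mathrm{Sym}$, and the claim follows from Goursat's lemma.

Computing in an orthogonal basis, one sees that commutators of symmetric endomorphisms with traceless symmetric ones span the alternating endomorphisms. Likewise, commutators of symmetric with alternating endomorphisms span the traceless symmetric ones. Hence $\Gamma_m$ contains all alternating endomorphisms for even $m$, and all traceless symmetric ones for odd $m$.

Suppose that $g \sigma_0 y = y + \lambda^m a$ with $g \in \Gamma$. If $m$ is even, then $(a, y) = 0$ because $g \sigma_0$ is unitary, so $a \equiv Xy$ for an alternating $X$. If $m$ is odd, then $a \equiv Xy$ for a symmetric $X$. We can make it traceless because $y^\perp$ contains a vector whose square is a unit, as $d - 2 \geq 3$. In both cases we can correct $g$ so that $g \sigma_0 y \equiv y \bmod \lambda^{m + 1}$. We conclude by compactness.
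\end{proof}

Apply Lemma \ref{lDetect} to each of the finitely many nonzero classes $b \in H^1(L, M_i)$, $i = 1, 2$, that are unramified outside $\Sigma$. By Chebotarev there is a place $v \notin \Sigma$ of good reduction with a Frobenius element $\sigma_v$ that agrees with $\sigma$ on $\mu_{p^N}$, on $T/p^N$ and on the field cut out by $b$. Put $y_v = y$ for the $i$-th curve and $y_v = 0$ for the other one; we say that $v$ \emph{belongs to} the $i$-th curve. Let $\Sigma'$ be the set of these places, chosen distinct. They split completely in $L$.

From now on all twisting data are taken on $\Sigma \cup \Sigma'$ and are applied on top of $t$. Thus $\Sigma'$ remains a valid choice after twisting.

\subsection{Lifting}
Let $\kappa$ be a twisting datum with values in $\Omega$. A \emph{coefficient module} is a finite $\Lambda[\Omega]$-module $B$, killed by $p^N$, with a semilinear action of $\Delta$. We give $T \otimes_\Lambda B$ the diagonal Galois action twisted by $\kappa$. Let $\tau_v$ be a generator of tame inertia at $v \in \Sigma'$.

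\begin{mydef}
A cocycle $z: G_K \to T \otimes B$ is \emph{permitted} if it is unramified outside $\Sigma$, $\Sigma'$ and the silent places, and if $z(\tau_v) \in y_v \otimes B$ for all $v \in \Sigma'$. For $v$ belonging to the curve in question we define $w_v(z) \in B$ and $u_v(z) \in B \otimes D$ by
\[
z(\tau_v) = y_v \otimes w_v(z), \qquad u_v(z) = h(z(\sigma_v), y_v),
\]
where $\tau_v$ is used to trivialize the Tate twist.
\end{mydef}

Both $w_v(z)$ and $u_v(z)$ depend only on the class of $z$. Locally at $v$, the values $w_v(z)$ and $z(\sigma_v)$ can be chosen freely, because $\sigma_v$ fixes $y_v \otimes B$ and $\mu_{p^N}$.

\begin{lemma}
\label{lLift}
Let $B \to B''$ be a surjection of coefficient modules with kernel $B'$, and let $z''$ be a permitted cocycle with values in $T \otimes B''$. For $v \in \Sigma$ let $\ell'_v: G_v \to T \otimes B$ be a cocycle lifting $z''|_{G_v}$. Then $z''$ lifts to a permitted cocycle $z$ with $z|_{G_v} - \ell'_v \in \partial(T \otimes B')$ for all $v \in \Sigma$.
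\end{lemma}

\begin{proof}
By induction we may assume that $B'$ is simple. Then $V = T \otimes B'$ is $M$ or $M(1)$, and so is its Cartier dual $V^\ast$. Let $S$ consist of $\Sigma \cup \Sigma'$ and the silent places where $t$ or $\kappa$ ramifies. Consider a class $b \in H^1(G_{K, S}, V^\ast)$ that is unramified at $\Sigma'$ and has $(b(\sigma_v), y_v) = 0$ for all $v \in \Sigma'$. It is unramified outside $\Sigma$, so its restriction to $L$ is zero by the choice of $\Sigma'$. Hence $b = 0$.

Poitou--Tate duality now gives two consequences. First, $H^2(G_{K, S}, V)$ injects into the sum of the local groups. Since $z''$ lifts locally at every place of $S$, it lifts globally. Second, we can change the lift by a class in $H^1(G_{K, S}, V)$ with arbitrary localizations at $\Sigma$, and with arbitrary localizations at $\Sigma'$ modulo the permitted ones. This proves the lemma.
\end{proof}

Let $z$ be permitted with coefficients in $B$, and take a further twisting datum with values in $\Omega'$. A \emph{deformation} of $z$ is a permitted cocycle $z'$ with coefficients in $B[\Omega']$ that has augmentation $z$, such that for $v \in \Sigma$ the difference $z'|_{G_v} - z|_{G_v}$ is the coboundary of an element of augmentation zero. By Lemma \ref{lLift} deformations exist, and a deformation over an intermediate quotient of $B[\Omega']$ can always be extended.

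\subsection{Reciprocity}
The usual formula for the tame cup product shows that, with a suitable sign convention,
\begin{equation}
\label{eCup}
\inv_v h(z \cup z') = w_v(z) \otimes \overline{u_v(z')} + u_v(z) \otimes \overline{w_v(z')}
\end{equation}
for $v \in \Sigma'$ belonging to the curve. The other places of $\Sigma'$ contribute zero. The values lie in $\calS = B \otimes \overline{B} \otimes D$. When $B$ is free over a quotient ring of $\Lambda[\Omega]$, we view $\calS$ as a module of square matrices and write $X^\ast$ for the conjugate transpose. We put $X^- = (X - X^\ast)/2$ and
\[
\beta(z) = \sum_v w_v(z) \otimes \overline{u_v(z)} \in \calS.
\]

\begin{lemma}
\label{lRecip}
Let $B = \Lambda[\Omega]/p^N$, and let $z$ be permitted with $z|_{G_v}$ cohomologous to $\ell_v$ for all $v \in \Sigma$. Then
\[
\beta(z) + \overline{\beta(z)} \in I_\Delta (B \otimes D).
\]
\end{lemma}

\begin{proof}
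The local invariants of $h(z \cup z) \in H^2(K, B \otimes D(1))$ have sum zero in the coinvariants $(B \otimes D)_\Delta$. By \eqref{eCup} it suffices to show that $\inv_v h(\ell_v \cup \ell_v)$ vanishes in $D_\Delta$ for $v \in \Sigma$. Over $L$ the group $\mu$ acts by endomorphisms, so there this cup product vanishes by the isotropy of Kummer classes. The invariant is therefore torsion. Now $-1 \in \Delta$ acts as $-1$ on $D/\Lambda$, so $D_\Delta = \Lambda_\Delta$. The latter is torsion-free because $\Lambda$ is the permutation module on $\mu \setminus \{1\}$.
\end{proof}

\section{Combinatorics}
\label{sComb}
Let $Q$ be a finite set. A function $\Phi$ from the subsets of $Q$ to an abelian group has a unique expansion
\[
\Phi(I) = \sum_{U \subseteq I} \Phi_U, \qquad \Phi_U = \sum_{I \subseteq U} (-1)^{|U \setminus I|} \Phi(I).
\]
We say that $\Phi$ has degree at most $m$ if $\Phi_U = 0$ for $|U| > m$. In our application we control only the coefficients with $|U| = m$. The next lemma shows that this is enough. The character sum estimate in its proof is that of Babai--Nisan--Szegedy \cite{BNS}.

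\begin{lemma}
\label{lComb}
Let $\calW$ be a finite abelian $p$-group, let $w \in \calW$ and let $m \geq 1$. For all sufficiently large $r$ the following holds with $Q = \{1, \dots, r\} \times \{1, \dots, m\}$. Let $\Phi$ be a $\calW$-valued function of degree at most $m$. Suppose that $\Phi_U = w$ for each row $U = \{b\} \times \{1, \dots, m\}$, and that $\Phi_U = 0$ for all other $U$ of size $m$. Then $\Phi(I) = \Phi(\varnothing) + w$ for some $I \subseteq Q$.
\end{lemma}

\begin{proof}
We may assume that $\Phi(\varnothing) = 0$ and $w \neq 0$. Choose $I$ uniformly at random.

For an integer $a$, the binomial coefficient $\binom{a - 1}{p^e - 1}$ is $1$ modulo $p$ if $p^e \mid a$, and is $0$ modulo $p$ otherwise. Apply this to each cyclic factor of $\calW/\langle w \rangle$. It shows that the indicator function of the event $\Phi(I) \in \langle w \rangle$ is an $\FF_p$-valued function of degree at most $m |\calW|$. This function is nonzero at $\varnothing$. By considering a monomial of maximal degree we see that the event has probability at least $2^{-m |\calW|}$.

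Let $\psi$ be a character of $\calW$ with $\psi(w) \neq 1$. Apply the Cauchy--Schwarz inequality once for each of the $m$ columns of $Q$. The resulting differences kill every monomial that misses a column, so only the rows survive. With $s_i, s_i'$ independent and uniform in $\{0, 1\}$, we get
\[
|\mathbb{E}\, \psi(\Phi(I))|^{2^m} \leq \Big(\mathbb{E}\, \psi\big(w \textstyle\prod_{i = 1}^m (s_i - s_i')\big)\Big)^r = \big(1 - 2^{-m} (1 - \operatorname{Re} \psi(w))\big)^r.
\]
By orthogonality of characters, $\Phi(I) = w$ has probability at least $2^{-m |\calW|}/|\langle w \rangle| - o(1)$ as $r \to \infty$, uniformly in $\Phi$.
\end{proof}

\section{Variation results}
\label{sVar}
The main result of this section is Theorem \ref{tSteer}, which changes one digit of the ramification at $\Sigma'$ in a prescribed way. We keep $t$, $N$ and $\Sigma'$ from Section \ref{sDual}.

\subsection{Abstract setup}
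Let $\mu' = \langle \gamma' \rangle$ be a subgroup of $\mu$, let $n'$ be its order, and put $\varpi = \gamma' - 1$. Given a twisting datum with values in $\mu'$, a \emph{perturbation} of a permitted cocycle $z$ is a permitted cocycle $z'$ for the twisted action such that $z' \equiv z \bmod \varpi$ and $z'|_{G_v} - z|_{G_v} \in \partial(\varpi T \otimes B)$ for $v \in \Sigma$.

We consider two situations. In each we are given, for both curves, a permitted cocycle $z$ whose coefficient module $B$ is free over a ring $\calO$. We define an invariant $\Phi(z)$ and groups $\calW_1 \supseteq \calW_2 \supseteq \dots$, taking products over the two curves.
\begin{itemize}
\item[(I)] Here $\calO = B = \Lambda/p^N$ and $\gamma' = \gamma$. We assume that $z \equiv c \bmod x$ and that $z|_{G_v}$ is cohomologous to $\ell_v$ for $v \in \Sigma$. Fix $v_1 \in \Sigma'$ with $(c(\sigma_{v_1}), y_{v_1}) \neq 0$ in $\FF_p$, so that $u_{v_1}(z)$ generates $\calS = D/p^N$. Put
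\[
\Phi(z) = \big(\beta(z), (w_v(z))_{v \neq v_1}\big), \qquad \calW_m = I_\Delta(x^m \calS) \times \prod_{v \neq v_1} x^m \calO.
\]
\item[(II)] Here $\calO = O_j/p^N$ and $\gamma' = \gamma^{p^{j - 1}}$, and $\Delta$ acts on $B$ through $\Gal(L_j/K)$. We assume that the coordinates of $z \bmod \fm$ are unramified outside $\Sigma$ and linearly independent in $H^1(L, M)$. With $\Tr$ the trace of $\Gal(L_j/K)$, put
\[
\Phi(z) = \Tr(\beta(z)^-), \qquad \calW_m = \Tr((\varpi^m \calS)^-).
\]
\end{itemize}
The last assumption of (II) also holds in (I). By the choice of $\Sigma'$ and Nakayama's lemma, it implies that the $u_v(z)$ generate $B \otimes D$. Both situations are preserved under perturbation.

\begin{theorem}
\label{tSteer}
Let $m \geq 1$ in situation \textup{(I)} and $m \geq 3$ in situation \textup{(II)}. Let $w \in \calW_m$, and let $\mathcal{Z}$ be a finite set of permitted cocycles that contains $z$, the others having arbitrary coefficient modules over $\Lambda$. Then there are a twisting datum with values in $\mu'$ and a perturbation of every member of $\mathcal{Z}$ such that
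\[
\Phi(z') \equiv \Phi(z) + w \bmod \calW_{m + 1},
\]
and such that $u_v$ and $w_v$ of every member of $\mathcal{Z}$ are unchanged modulo $\varpi^m$.
\end{theorem}

We will construct a set $Q$ of silent primes at which $t$ is unramified, one prime at a time. Each $q \in Q$ comes with a twisting datum $\kappa_q$ with values in $\mu'$ that is totally ramified at $q$ and unramified at the other primes of $Q$. Together these give a datum with values in $\mu'^Q$, and we will construct compatible deformations $z_Q$ of $z$.

\subsection{Adding one prime}
Suppose that $Q$ and $z_Q$ have been constructed. Put $\mathcal{R} = \calO[\mu'^Q]$. For $q \in Q$ let $\xi_q = [\gamma'] - 1$, taken in the factor indexed by $q$, and write $\xi_U = \prod_{q \in U} \xi_q$. Define the ideals
\[
\fa = (\xi_q : q \in Q), \qquad \fb = (\varpi) + (\xi_q^2 : q \in Q) + \fa^m.
\]
The ring $\calO/\varpi$ is killed by $n'$, so $\mathcal{R}/\fb$ is free over it with basis the $\xi_U$ with $|U| < m$.

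For the new prime we use the induced module $\Omega = \Z[\Delta] \otimes \mu'$, which comes with a natural map to $\mu'$. Let $\fj$ be the augmentation ideal of $\mathcal{R}' = \mathcal{R}[\Omega]$ over $\mathcal{R}$, and put
\[
\fj_2 = \fj^2 + \fb \fj, \qquad \fj_1 = \fa^{m - 1} \fj + \fj_2.
\]
Then $\fj/\fj_2 = (\mathcal{R}/\fb) \otimes \Omega$ is an induced $\Delta$-module. By a \emph{continuation} of $z_Q$ we mean the following: a new silent prime $q$, at which the previous data are unramified; a twisting datum with values in $\Omega$, unramified at $Q$, whose image $\kappa_q$ in $\mu'$ is totally ramified at $q$; and a deformation of $z_Q$ along this datum.

\begin{prop}
\label{pPrime}
There is a continuation $z^0$ with the following property. Let $s_v \in B \otimes \fj_1$ for $v \in \Sigma'$, and for each curve put $P = \sum_v s_v \otimes \overline{u_v(z_Q)}$. In situation \textup{(I)} assume that $P \in I_\Delta(\calS \otimes \fj_1)$. In situation \textup{(II)} assume that $m \geq 3$ and $P^\ast = -P$. Then there is a continuation $z^1$ with
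\[
u_v(z^1) \equiv u_v(z^0), \qquad w_v(z^1) \equiv w_v(z^0) + s_v \pmod{\fj_2}.
\]
\end{prop}

\begin{proof}
Let $V$ be the direct sum over the two curves of $T \otimes B \otimes \mathcal{R}/\fb$. In this proof $z$ denotes the image of $z_Q$ in $V$. Let $S$ consist of $\Sigma \cup \Sigma'$ and the silent places ramified so far.

The inertia group at $q_0$ acts on $V$ through the scalar $\gamma$. For $q \in Q$, some inertia element $\gamma_q \in G_L$ acts as the scalar $1 + \xi_q$. These central elements of $p$-power order act trivially on every simple $G_L$-quotient of $V$. By Lemma \ref{lSd}, the image of $z$ in such a quotient is a nontrivial linear combination of the coordinates of $z$ modulo the maximal ideal. Hence:
\begin{equation}
\label{eGenerate}
\text{the class of $z|_{G_L}$ is nonzero in every nonzero quotient of $V$.}
\end{equation}
In particular, the values on $G_L$ of any cocycle cohomologous to $z$ generate $V$.

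\paragraph{Step 1: deformations modulo $\fj_2$.} Let $G_K$ act on $(V \otimes \Omega) \oplus \Omega$ by
\[
g(a, e) = (ga - z(g) \otimes ge, ge).
\]
A direct computation shows that $(z_2, \kappa)$ is a cocycle in this module if and only if $\kappa$ is a cocycle and $z_Q + z_2 + z \otimes \kappa$ is a cocycle modulo $\fj_2$ for the action twisted by $\kappa$. Here $z \otimes \kappa$ is the pointwise product. Suppose that
\[
(z_2, \kappa)|_{G_v} = (a_v, 0) + \partial(n_v, e_v).
\]
Then $\kappa|_{G_v} = \partial e_v$, and after multiplication by $[e_v]$ the restriction of our cocycle to $G_v$ becomes $z_Q|_{G_v} + a_v + \partial n_v$.

The module above is induced from the $G_L$-module $\calE = V \oplus \Z/n'$ with action $g(a, e) = (ga - e z(g), e)$. We use Shapiro's lemma and Lemma \ref{lLift}. To give a continuation, it is then enough to give a class in $H^1(L, \calE)$ with the following two properties.
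\begin{itemize}
\item Its localizations at the places $\mathfrak{p}$ above $S$ come from classes $a_{\mathfrak{p}} \in H^1(L_{\mathfrak{p}}, V)$, which are permitted above $\Sigma'$ and zero elsewhere.
\item Outside $S$ it is ramified at a single prime $\fq$, which lies above a silent prime that splits completely in $L$, and its image in $\Z/n'$ is totally ramified there.
\end{itemize}

By (H1) there is a prime $\fq^0$ of the kind just described that also splits in the maximal abelian extension of $L$ of exponent $n$ unramified outside $S$. Class field theory gives an element of $L^\ast$ that is a local $n$-th power above $S$ and whose divisor is $\fq^0$ modulo $n$. Its Kummer class gives a twisting datum. Let $z^0$ be any deformation along it, let $(a^0_{\mathfrak{p}})$ be the corresponding local classes, and let $\sigma$ be a Frobenius element at $\fq^0$.

The local cocycles $\tau_v \mapsto y_v \otimes s_v$, $\sigma_v \mapsto 0$ define classes $a_{\mathfrak{p}}$ above $\Sigma'$, with values in $\fa^{m - 1} V$. We put $a_{\mathfrak{p}} = 0$ at the other places above $S$. Our task is to realize $(a^0_{\mathfrak{p}} + a_{\mathfrak{p}})$.

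\paragraph{Step 2: duality.} Since $\sigma - 1$ is invertible on $V$, there is a unique $\sigma$-invariant $e_\sigma \in \calE$ with second coordinate $1$. It generates the $G_L$-module $\calE$ by \eqref{eGenerate}. Let $\calK$ be the kernel of the action of $G_{EL}$ on $\calE$. For $\tau \in \calK$, let $\fq$ be a prime of degree $1$ with Frobenius $\tau \sigma$ in a sufficiently large finite extension. It lies above a silent prime.

By Poitou--Tate duality, local classes $(a'_{\mathfrak{p}})$ come from a class unramified outside $S \cup \{\fq\}$ with residue $e_\sigma$ at $\fq$ if and only if
\[
\sum_{\mathfrak{p}} \inv_{\mathfrak{p}}(a'_{\mathfrak{p}} \cup b) + \langle e_\sigma, b(\sigma) \rangle + \langle e_\sigma, b(\tau) \rangle = 0 \quad \text{for all } b \in H^1(G_{L, S}, \calE^\ast).
\]
Here we normalize residues so that the class of $z^0$ has residue $e_\sigma$. The identity then holds for $a' = a^0$ and $\tau = 1$. As $\tau$ varies, the functionals $b \mapsto \langle e_\sigma, b(\tau) \rangle$ form a group. Since $b(\calK)$ is a submodule of $\calE^\ast$ and $e_\sigma$ generates $\calE$, the annihilator of this group consists of the $b$ that vanish on $\calK$. Write $b_0$ for the image of $b$ in $H^1(L, V^\ast)$. It remains to prove that
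\begin{equation}
\label{eOrth}
\sum_{\mathfrak{p}} \inv_{\mathfrak{p}}(a_{\mathfrak{p}} \cup b_0) = 0 \quad \text{whenever } b|_{\calK} = 0.
\end{equation}

Write $a_{\mathfrak{p}} = \sum_{|U| = m - 1} \xi_U a_{\mathfrak{p}, U}$, where $a_{\mathfrak{p}, U}$ vanishes on Frobenius, and put
\[
P_U = \sum_{\mathfrak{p}} \inv_{\mathfrak{p}} h(a_{\mathfrak{p}, U} \cup z) \bmod \fa.
\]
This is a matrix in $\calS/\varpi$. By \eqref{eCup}, the sum $\sum_U P_U \xi_U \otimes \gamma'$ is the image of $P$ in
\[
(\calS \otimes \fj/\fj_2)_\Delta = \calS \otimes (\mathcal{R}/\fb) \otimes \mu'.
\]
The involution acts on $\xi_U \otimes \gamma'$ as $(-1)^m$. So $P_U = 0$ in situation (I), and $P_U^\ast = (-1)^{m + 1} P_U$ in situation (II).

\paragraph{Step 3: classes that vanish on $\calK$.} If $m = 1$, then $V = \widetilde{M}_1 \oplus \widetilde{M}_2$, $z = (c_1, c_2)$ and $\calK = G_{EL}$. By Lemma \ref{lSd} each component of $b_0$ is a multiple of $c_i$. Thus \eqref{eOrth} follows from $P_\varnothing = 0$.

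Let $m \geq 2$, and let $\calK_0$ be the kernel of the action of $G_{EL}$ on $V$. On $\calK_0$ both $z$ and $b_0$ are homomorphisms, and the kernel of $z$ is $\calK$. Hence $b_0 = \chi \circ z$ on $\calK_0$, for a $G_L$-homomorphism $\chi: z(\calK_0) \to V^\ast$. Any cocycle $a$ satisfies
\begin{equation}
\label{eComm}
a([g', g]) = (g' - 1) a(g) - (g - 1) a(g')
\end{equation}
if the commutator $[g', g]$ acts trivially on the module. Take $g' = \gamma_q$. Since $q$ is silent, we may change $z$ by a coboundary so that $z(\gamma_q) = 0$. Applying \eqref{eComm} to $z$ and to $b_0$, we find that $\xi_q V \subseteq z(\calK_0)$ and that $(\gamma_q - 1) b_0$ is cohomologous to $\chi(\xi_q z)$.

For $|U| = m - 1$ define $\Theta_U(a, a') = \langle a, \chi(\xi_U a') \rangle$. This is a $G_L$-invariant bilinear form on $V/\fa V$. Moving $\xi_U$ across the pairing, we see that the sum in \eqref{eOrth} equals
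\[
(-1)^{m - 1} \sum_U \sum_{\mathfrak{p}} \inv_{\mathfrak{p}} \Theta_U(a_{\mathfrak{p}, U} \cup z).
\]
By Lemma \ref{lSd} and Nakayama's lemma, $\Z_p[G_L]$ surjects onto the product of the rings $\End_\Lambda(T)$ for the two curves. In coordinates we therefore have
\[
\Theta_U(a, a') = \sum_{r, s} \theta_{rs}(h(a_r, a'_s)).
\]
Here $r$ and $s$ are coordinates for the same curve, and the $\theta_{rs}: D \otimes \calO/\varpi \to \Q/\Z$ are additive. The contribution of $U$ is then $\pm\sum_{r, s} \theta_{rs}((P_U)_{rs})$, which is zero in situation (I).

In situation (II) we have $|U| \geq 2$. Commutators of elements of $\calK_0$ lie in $\calK$. Applying \eqref{eComm} to $b$ gives $\langle a, \chi a' \rangle = \langle a', \chi a \rangle$ for all $a, a' \in z(\calK_0)$. Split $U$ into two nonempty parts $U_1$ and $U_2$, and apply this identity to $\xi_{U_1} a$ and $\xi_{U_2} a'$ with $a, a' \in V$. We get $\Theta_U(a', a) = (-1)^{m - 1} \Theta_U(a, a')$, that is, $\theta_{sr}(\bar{e}) = (-1)^m \theta_{rs}(e)$. Together with $P_U^\ast = (-1)^{m + 1} P_U$, this shows that the contribution of $U$ equals its own negative. Since $p$ is odd, \eqref{eOrth} follows.
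\end{proof}

\subsection{Proof of Theorem \ref{tSteer}}
For $I \subseteq Q$, let $\varepsilon_I: \calO[\mu'^Q] \to \calO$ be the homomorphism that is tautological on the factors indexed by $I$ and trivial on the others. Then $z_I = \varepsilon_I(z_Q)$ is a perturbation of $z$ for the datum $\prod_{q \in I} \kappa_q$. Put
\[
\Psi_U = \sum_{I \subseteq U} (-1)^{|U \setminus I|} \varepsilon_I.
\]
This map sends a group element $(\zeta_q)_q$ to $\prod_{q \in U} (\zeta_q - 1)$. So it takes values in $\varpi^{|U|} \calO$, and it commutes with $\Delta$ and with the involution.

The coefficients $\Phi_U$ of the function $I \mapsto \Phi(z_I)$ are obtained by applying $\Psi_U$ to $\beta(z_Q)$ and to the $w_v(z_Q)$. We claim that $\Phi_U \in \calW_{|U|}$ for $U \neq \varnothing$. This is clear except for the first coordinate in situation (I). There it follows from Lemma \ref{lRecip} and the identity
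\begin{equation}
\label{eHalf}
2 \Psi_U(\rho) = \Psi_U(\rho + \bar{\rho}) + \big(\Psi_U(\rho) - \overline{\Psi_U(\rho)}\big),
\end{equation}
because the involution on $D$ is an element of $\Delta$.

Next we claim that, when adding a prime $q$, we can prescribe $\Phi_U \in \calW_m/\calW_{m + 1}$ simultaneously for all $U$ of size $m$ that contain $q$. View $\Psi_U$ as a map on $\mathcal{R}'$ through $\Omega \to \mu'$. It sends $\fj_2$ into $\varpi^{m + 1} \calO$. The elements
\[
\eta_U = \xi_{U \setminus \{q\}} \big([1 \otimes \gamma'] - 1\big) \in \fj_1
\]
satisfy $\Psi_U(\eta_U) = \varpi^m$ and $\Psi_U(\eta_{U'}) = 0$ for $U' \neq U$. In Proposition \ref{pPrime} we have
\[
\rho := \beta(z^1) - \beta(z^0) - P \in \calS \otimes \fj_2.
\]
It suffices to show that the coefficients of $z^1$ can differ from those of $z^0$ by arbitrary elements of $\calW_m/\calW_{m + 1}$.

In situation (II), take arbitrary $X_U \in \calS$. Since the $u_v(z_Q)$ generate, we can choose the $s_v$ so that $P = \sum_U (\eta_U X_U)^-$. Then $\Phi_U$ changes by $\Tr((\varpi^m X_U)^-)$ modulo $\calW_{m + 1}$, as required.

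In situation (I), let $\delta$ generate $\Delta$, and take arbitrary $X_U \in \calS$ and $\lambda_{U, v} \in \calO$. Put $s_v = \sum_U \lambda_{U, v} \eta_U$ for $v \neq v_1$, and choose $s_{v_1}$ so that $P = (\delta - 1) \sum_U \eta_U X_U$. Then $\Phi_U$ changes by
\[
\big((\delta - 1)(x^m X_U) + \Psi_U(\rho), (x^m \lambda_{U, v})_v\big) \bmod \calW_{m + 1}.
\]
By Lemma \ref{lRecip}, $\rho + \bar{\rho}$ lies in $I_\Delta(\calS \otimes \mathcal{R}')$. Now $\mathcal{R}' = \mathcal{R} \oplus \fj$, and $H_1(\Delta, \calS \otimes \fj/\fj_2) = 0$ because this module is induced. Hence $\rho + \bar{\rho} \in I_\Delta(\calS \otimes \fj_2)$. Equation \eqref{eHalf} gives $\Psi_U(\rho) \in I_\Delta(x^{m + 1} \calS)$, which proves the claim.

Adding later primes does not change the earlier coefficients. So we can construct arbitrarily large sets $Q$ with all coefficients of size $m$ prescribed modulo $\calW_{m + 1}$. Choose any deformations over $\mu'^Q$ of the other members of $\mathcal{Z}$. Modulo $\varpi^m$, the values $u_v$ and $w_v$ of all the specializations are functions of $I$ of degree less than $m$. Append them to $\Phi(z_I) \bmod \calW_{m + 1}$. The resulting function takes values in a finite $p$-group that does not depend on $Q$, and Lemma \ref{lComb} with target $(w, 0)$ completes the proof. \qed

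\section{Proof of the main theorems}
\label{sMain}
We first prove the two propositions of Section \ref{sSelmer}, which completes the proof of Theorem \ref{tCurves}. We then pass from curves to hypersurfaces.

\subsection{Proof of Proposition \ref{pExist}}
Choose $\Sigma'$ for $t_0$ and $N$. By Lemma \ref{lLift}, $c$ lifts to a permitted cocycle $z$ with values in $T/p^N$ that satisfies all the conditions of a solution, except that it may ramify at $\Sigma'$. We are in situation (I).

As $w_v(c) = 0$, all $w_v(z)$ and $\beta(z)$ are divisible by $x$. Lemma \ref{lRecip} shows that $\beta(z) \in I_\Delta \calS$, because $\beta(z) - \overline{\beta(z)} \in I_\Delta \calS$. Since $-1 \in \Delta$ acts as $-1$ on $\calS/x\calS$, this module has trivial homology, and so $I_\Delta \calS \cap x\calS = I_\Delta(x \calS)$. Thus $\Phi(z) \in \calW_1$.

Apply Theorem \ref{tSteer} with $w = -\Phi(z)$ for $m = 1, 2, \dots$ in turn. Since $\calW_m = 0$ for large $m$, we reach a twist and a cocycle with $\Phi(z) = 0$. Then $w_v(z) = 0$ for $v \neq v_1$, and $\beta(z) = 0$ forces $w_{v_1}(z) = 0$ as well. So $z$ is a solution. \qed

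\subsection{Proof of Proposition \ref{pRealize}}
\paragraph{Step 1: a gap in the Selmer group.} Write $\Sel(L_j, W_j)$ as a sum of cyclic and cofree $O_j$-modules. The number of summands is at most $\dim H^1(G_{L_j, \Sigma}, M)$, for every twist. For $a \geq 0$ put
\[
\nu = a + 3k + nN'.
\]
By the pigeonhole principle there is an $a$, bounded independently of the twist, such that for both curves every summand is either killed by $p^a$ or contains a copy of $O_j/p^{2\nu + a}$. We take $N$ to be at least $2\nu + a$ for every $a$ within this bound.

Let $t$ be a twist with a solution $z$ of level $N$, realized at all $j' < j$, and choose $a$ for this twist. Write $z_j$ for the image of $z$ in $T_j/p^N$. Since $W_j$ has no invariants, $\Sel(L_j, T_j/p^e) = \Sel(L_j, W_j)[p^e]$ for all $e$. Let $Y$ be the image of $\Sel(L_j, T_j/p^{2\nu + a})$ in $\Sel(L_j, T_j/p^{2\nu})$. By the choice of $a$ and Proposition \ref{pParity}:
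\begin{itemize}
\item $Y$ is free of odd rank $s$ over $\calO = O_j/p^{2\nu}$, and $Y/\fm Y$ injects into $H^1(L, M)$;
\item $z_j \in Y$ is Galois invariant and is part of a basis, as it reduces to $c$;
\item every element of $\Sel(L_j, T_j/p^\nu)$ is congruent modulo $p^{\nu - a}$ to an element of $Y$.
\end{itemize}

\paragraph{Step 2: a form whose kernel is close to $z_j$.} The group $\Gal(L_j/K)$ acts faithfully on $O_j$ and semilinearly on $Y' = \Hom_{\calO}(Y/\calO z_j, \calO)$. The different of $O_j$ divides $p^k$. Using a basis of $O_j$ over its ring of invariants and the dual basis, we see that the invariants of $Y'$ generate a submodule containing $p^k Y'$. By Nakayama's lemma, this submodule is generated by $s - 1$ invariant elements $e_1, \dots, e_{s - 1}$. Put
\[
\beta_0(y, y') = \sum_{r = 1}^{(s - 1)/2} \Big(e_{2r - 1}(y) \overline{e_{2r}(y')} - e_{2r}(y) \overline{e_{2r - 1}(y')}\Big).
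\]
This form is invariant and skew-Hermitian. The elementary divisors of the matrix of the $e_r$ divide $p^k$. So for $2k \leq e \leq 2\nu$ we have
\begin{equation}
\label{eKernel}
\beta_0(Y, y') \equiv 0 \bmod p^e \quad \Longrightarrow \quad y' \in \calO z_j + p^{e - 2k} Y.
\end{equation}

\paragraph{Step 3: twisting.} Choose $\Sigma'$ for $t$ and the level $2\nu$. For classes over $L_j$ we define permitted local conditions at all places $\mathfrak{p}$ above $\Sigma'$ by conjugation, and we write $u = (u_{\mathfrak{p}})$ and $w = (w_{\mathfrak{p}})$.

Put $B = \Hom_{\calO}(Y, \calO)$. The inclusion of $Y$ in $H^1(L_j, T_j/p^{2\nu})$ is an invariant class in $H^1(L_j, T \otimes B)$. It descends to a cocycle $\mathbf{z}$ over $K$, which is in situation (II) and has $\Phi(\mathbf{z}) = 0$. Now $\calS$ is the module of sesquilinear forms on $Y$ with values in $D \otimes \calO$. We regard $\beta_0$ as an element of $\calS$ through the inclusion $\Lambda \subseteq D$.

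Let $\mathcal{Y}$ be the Selmer group of $T_j/p^\nu$ over $L_j$ with the conditions above $\Sigma'$ relaxed to the permitted ones. By Shapiro's lemma its elements are permitted classes over $K$ with induced coefficients. Let $\mathcal{Z}$ consist of $\mathbf{z}$, of $z \bmod p^{2\nu}$ and of representatives for $\mathcal{Y}$.

In $O_j$ the elements $\varpi^{p - 1}$ and $p$ generate the same ideal. Apply Theorem \ref{tSteer} to $\mathbf{z}$ for $m = (p - 1)\nu, (p - 1)\nu + 1, \dots$ in turn. We obtain a twist $t'$ and perturbations, denoted by a prime, such that
\begin{equation}
\label{eTarget}
\Phi(\mathbf{z}') = \Tr(p^\nu \beta_0) = [L_j : K] \, p^\nu \beta_0,
\end{equation}
and such that $u$ and $w$ are unchanged modulo $\varpi^{(p - 1)\nu}$ on $\mathcal{Z}$.

As $\varpi^n \in p\Lambda$ and $\nu \geq nN'$, the cocycle $z' \bmod p^{N'}$ is unramified at $\Sigma'$. It is therefore a solution of level $N'$ for $t'$. For $j' < j$ we have $\varpi = 0$ in $O_{j'}$. So neither $A_{j'}$ nor the image of $z$ there has changed, and $z'$ is realized at $j'$.

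\paragraph{Step 4: realization at $j$.} By Proposition \ref{pParity} and $(\mathrm{F}_p)$, the variety $A_j$ for the twist $t'$ has positive rank over $L_j$. Let $b \in H^1(L_j, T_j)$ be the Kummer class of an element of $A_j(L_j) \otimes \Z_p$ that is not divisible by $\lambda$. We will pair $b$ with the perturbed classes. All of these satisfy the Kummer conditions above $\Sigma$, so only $\Sigma'$ contributes to the reciprocity law over $L_j$.

For $\eta \in \mathcal{Y}$, reciprocity for $\eta' \cup b$ gives $\sum_{\mathfrak{p}} w_{\mathfrak{p}}(\eta) \overline{u_{\mathfrak{p}}(b)} \equiv 0 \bmod p^\nu$. By Poitou--Tate duality for the twist $t$, the annihilator of $w(\mathcal{Y})$ is $u(\Sel(L_j, T_j/p^\nu))$. By Step 1 there is thus an element $y_b \in Y$ with
\[
u(b) \equiv u(y_b) \equiv u(\mathbf{z}'(y_b)) \bmod p^{\nu - a}.
\]
For $y \in Y$, reciprocity for $\mathbf{z}'(y) \cup b$ gives $\sum_{\mathfrak{p}} w_{\mathfrak{p}}(\mathbf{z}'(y)) \overline{u_{\mathfrak{p}}(b)} \equiv 0 \bmod p^{2\nu}$. Since $w(\mathbf{z}'(y))$ is divisible by $p^\nu$, it follows that
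\[
(\Tr \beta(\mathbf{z}'))(y, y_b) = \sum_{\mathfrak{p}} w_{\mathfrak{p}}(\mathbf{z}'(y)) \overline{u_{\mathfrak{p}}(\mathbf{z}'(y_b))} \equiv 0 \bmod p^{2\nu - a}.
\]
Reciprocity for $\mathbf{z}' \cup \mathbf{z}'$ shows that $\Tr \beta(\mathbf{z}')$ is skew-Hermitian, so it equals $\Phi(\mathbf{z}')$. The $p$-adic valuation of $[L_j : K]$ is at most $k - 1$, and $p(D \otimes O_j) \subseteq O_j$. Hence \eqref{eTarget} gives $\beta_0(Y, y_b) \equiv 0 \bmod p^{\nu - a - k}$. By \eqref{eKernel} and the choice of $\nu$, there is $\theta \in O_j$ with
\[
u(b) \equiv \theta u(z_j) \equiv \theta u(z'_j) \bmod p^{N'}.
\]

The map $u$ is injective on $\Sel(L_j, T_j/p^{N'})$. Indeed, a nonzero kernel would contain a nonzero class killed by $\lambda$. Such a class comes from $H^1(L_j, M)$ and is unramified outside $\Sigma$, which contradicts the choice of $\Sigma'$. So $b \equiv \theta z'_j \bmod p^{N'}$. As $b$ is nonzero modulo $\lambda$, the element $\theta$ is a unit. Thus $z'_j \bmod p^{N'}$ comes from $A_j(L_j)$. \qed

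\subsection{Proof of Theorems \ref{tIndex} and \ref{tApprox}}
\label{ssFinal}
Suppose that we are given local zero-cycles $\mathfrak{z}_v$ of the same degree $\delta$. For Theorem \ref{tIndex} we take $\delta = \operatorname{lcm}_v \ind(X_v)$. This number divides $\ind(X)$, which divides $d$. Fix a prime $p \mid d$, let $n$ be the $p$-part of $d$, and take $N$ with $p^N > d$. For Theorem \ref{tIndex} it is enough to find a zero-cycle whose degree has the same $p$-adic valuation as $\delta$.

Let $X^\circ \subseteq X$ be the open set $F_1 \neq 0$, and let $\mathfrak{h}$ be a line section supported on $X^\circ$. For Theorem \ref{tApprox} it is enough to find an approximating zero-cycle of degree congruent to $\delta$ modulo $p^N d$, since we can then add a multiple of $p^N \mathfrak{h}$. Both tasks descend along extensions of degree prime to $p$, by taking norms. So we may assume that $[K_0(\mu_p) : K_0] = 2$.

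\paragraph{Step 1: the base field.} Let $r_i$ be the number of variables of $F_i$. A pair of vectors $(a, b)$ gives a binary form $F_i(X_0 a + X_1 b)$. Let $Z_i \subseteq \PP^{2r_i - 1}$ be the locus of pairs for which this form is zero or has at most $d - 2$ distinct roots. It has codimension at least $2$. Indeed, dependent pairs have codimension $r_i - 1 \geq 2$, while a smooth plane section of $F_i = 0$ has only finitely many flex and bitangent lines, and every nonzero effective divisor on the Grassmannian of lines is ample.

Enlarge $S$ so that it contains the places above $2p\infty$ and so that the following hold at every $v \notin S$: the set $X^\circ(K_{0, v})$ is nonempty, the forms $F_i$ are integral, and the reduction of $Z_i$ is the corresponding locus over the residue field and misses a rational point.

For $v \in S$, move $\mathfrak{z}_v$ into $X^\circ$. Then add $p^N d$ times an effective cycle and a multiple of $p^N \mathfrak{h}$. In this way the cycles $\mathfrak{z}_v$ become effective of a common degree $r \equiv \delta \bmod p^N d$. By Krasner's lemma there is an extension $K/K_0$ of degree $r$ such that, for $v \in S$, the algebra $K \otimes K_{0, v}$ is the product of the residue fields of $\mathfrak{z}_v$, counted with multiplicity. We also require that one further place, split in $K_0(\mu_p)$, is inert in $K$. This ensures that $[K(\mu_p) : K] = 2$.

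We obtain points $\mathbf{x}_w \in X^\circ(K_w)$, for the places $w$ of $K$ above $S$, whose norms add up to the $\mathfrak{z}_v$. It now suffices to find a zero-cycle on $X_K$ of degree prime to $p$. If $d = n$, we want in addition that it has degree $1$ and agrees with each $\mathbf{x}_w$ in $\CH_0/p^N$.

\paragraph{Step 2: the lines.} We choose points of $\PP^{2r_i - 1}(K)$, with associated binary forms $f_i$, subject to finitely many nonempty open local conditions.
\begin{itemize}
\item At $w$ above $S$, the $i$-th line passes close to the $i$-th group of coordinates of $\mathbf{x}_w$. After rescaling by a $d$-th root close to $1$, we obtain vectors $a_{i, w}$ with $f_1(a_{1, w}) = f_2(a_{2, w}) \neq 0$ that define a point of $X$ close to $\mathbf{x}_w$. It has the same class in $\CH_0/p^N$, because this class is locally constant \cite[Lemme 1.8]{Wit}.
\item The generic line section of a smooth hypersurface has geometric Galois group $S_d$. For each conjugacy class of $S_d \times S_d$ we take a large place split in $K(\mu_p)$, and we prescribe reductions of the lines with Frobenius in that class. A subgroup that meets every conjugacy class is the whole group, so (H1) holds.
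\item At $2(k + 1)$ large places inert in $K(\mu_p)$ we impose (H2). By the Weil bound, the reduction of a smooth plane section has a rational point with an ordinary tangent. A general lift of that tangent gives a nodal form. A transversal line through a rational point gives a smooth form with a root.
\end{itemize}
We also require that the chosen point does not reduce into $Z_i$ at any place that is not above $S$. This is possible for the following reason. Choose a point $\mathbf{a} \notin Z_i$ that satisfies the conditions above. It reduces into $Z_i$ at only finitely many such places. Choose $\mathbf{b}$ that does not reduce into $Z_i$ at those places, and such that the line joining $\mathbf{a}$ and $\mathbf{b}$ misses $Z_i$. The reduction of this line meets that of $Z_i$ at only finitely many places, and at each of them $\mathbf{a}$ or $\mathbf{b}$ is acceptable. Weak approximation on the line gives the desired point.

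\paragraph{Step 3: conclusion.} Choose $\Sigma_0$ containing the places above $S$. At those places take $t_w = f_1(a_{1, w})^{-1}$, and let $P_{i, w}$ be the point $(a_{i, w}, 1)$. At the other places of $\Sigma_0$ take $t_w = 1$. There, after scaling by a $d$-th power, $f_i$ is integral and its reduction has a simple root. The reduction of $y^n = f_i$ is then geometrically integral. The Weil bound and Hensel's lemma provide a local divisor of degree $1$.

Theorem \ref{tCurves} now gives $t$ and divisors $P_i$ of degree $1$ on $C_{i, t}$. We move them away from $y = 0$. Over some extension of $K$ of degree prime to $p$, we then have vectors $a_1$ and $a_2$ with $f_1(a_1) = e^n f_2(a_2) \neq 0$ for some scalar $e$. The polynomial $X^{d/n} - e$ has an irreducible factor of degree prime to $p$. After adjoining a root of this factor, $e^n$ becomes a $d$-th power, and we obtain a point of $X$. So $X_K$ has a closed point of degree prime to $p$. This proves Theorem \ref{tIndex}.

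If $d = n$, the formula $((a_1, y_1), (a_2, y_2)) \mapsto (y_2 a_1 : y_1 a_2)$ defines a rational map from $C_{1, t} \times C_{2, t}$ to $X_K$. As both varieties are smooth and projective, it induces a homomorphism on $\CH_0$ that preserves degrees and is compatible with field extensions. The map is unchanged if $y_1$ and $y_2$ are multiplied by the same scalar $r_w$. Hence the image of $P_1 \times P_2$ has degree $1$ and agrees with $\mathbf{x}_w$ in $\CH_0/p^N$ for every $w$ above $S$. This proves Theorem \ref{tApprox}. \qed

\end{document}
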